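\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\mE}{\mathbb{E}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pc}{p_\mathrm{c}}
\newcommand{\vep}{\varepsilon}
\newcommand{\Proof}[1]{\paragraph{\it #1}}
\newcommand{\QED}{\hspace*{\fill}\rule{7pt}{7pt}\smallskip}

\title{Hyperscaling for long-range oriented percolation in $1+1$ space-time dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider critical oriented percolation in $1+1$ dimensions in which a bond of length $|x|$ is occupied with probability of order $|x|^{-1-\alpha}$. Let $\theta_t,\chi_t,\xi_t$ be the survival probability, the expected population and the gyration radius at time $t$. For every $\alpha\in(\frac12,1)$, we prove that $\chi_t\asymp\xi_t\theta_t^2$ and $\xi_t^\alpha\asymp t\chi_t$ for all $t$. Hence, if any one of the associated exponents $\rho,\eta,\nu$ exists, then all three do, and $\nu=\eta+2\rho=(1+\eta)/\alpha$. This extends Sakai's hyperscaling theorem \cite{s18} to non-planar models of infinite range, down to the sharp threshold $\alpha=\frac12$. The key to the proof is a Harnack-type inequality, which replaces the box-crossing property.
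\end{abstract}

\section{Introduction and the main results}
Oriented percolation is a basic lattice model of an infection that may die out or persist. Below the upper-critical dimension, a critical cluster that survives for a long time is expected to be as dense, in the region it occupies, as the infection started from all sites. This property is called hyperscaling.

Fix $\alpha\in(0,1)$ and a symmetric function $J:\Z\to[0,1]$ with $\max J=1$ and
\begin{align}
J(x)\asymp|x|^{-1-\alpha}\qquad(x\ne0),
\end{align}
where $f\asymp g$ means that $f/g$ is bounded away from zero and infinity. For $p\in[0,1]$, the bond from $(x,t)$ to $(y,t+1)$ has length $|y-x|$ and is occupied with probability $pJ(y-x)$. Different bonds are independent. For $A\subset\Z\times\Z_+$, let $\cC_t(A)$ be the set of $y$ such that $(y,t)$ is reached from $A$ by an occupied path, possibly of length zero. We identify $A\subset\Z$ with $A\times\{0\}$, and write $o=\{0\}$.

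The quantities of interest are
\begin{align}
\theta_t(A)=\mP\big(\cC_t(A)\ne\varnothing\big),&&
\chi_t(A)=\mE|\cC_t(A)|,&&
G_t(A)=\sum_{s=0}^{t-1}\chi_s(A).
\end{align}
We omit the argument when $A=o$. The two-point function $\tau(x,t)=\mP(x\in\cC_t(o))$ has no second moment. Following \cite{cs11}, we therefore fix any $q\in(0,\alpha)$ and use the gyration radius of order $q$:
\begin{align}
\xi_t=\bigg(\frac1{\chi_t}\sum_x|x|^q\tau(x,t)\bigg)^{1/q}.
\end{align}

The critical point is $\pc=\sup\{p:G_\infty<\infty\}$, which is also the threshold for survival \cite{ab87}. By thinning, $p^{-t}\theta_t$ and $p^{-t}\chi_t$ are nonincreasing in $p$, so $\theta_t$ and $\chi_t$ are continuous in $p$. Since $\chi_{s+t}\le\chi_s\chi_t$, it follows that $\chi_t\ge1$ for all $t$ at $\pc$, and that $G_\infty\uparrow\infty$ as $p\uparrow\pc$.

The critical exponents, if they exist, are defined at $p=\pc$ by
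\begin{align}
\theta_t=t^{-\rho+o(1)},&&\chi_t=t^{\eta+o(1)},&&\xi_t=t^{\nu+o(1)}.
\end{align}
Sakai proved the inequality $d\nu\ge\eta+2\rho$ in every spatial dimension $d$ \cite{s02}. For the nearest-neighbor model with $d=1$, he also proved $\chi_t\ge c\,\xi_t\theta_t^2$ (with $q=2$), which gives equality if two of the exponents exist \cite{s18}. He left open the question of models with longer bonds.

Our result is as follows.

\begin{thm}\label{thm:main}
Let $\alpha\in(\frac12,1)$ and $p=\pc$.
\begin{enumerate}[(i)]
\item
Uniformly in $t\in\N$,
\begin{align}\label{main}
\chi_t\asymp\xi_t\theta_t^2,&&\xi_t^\alpha\asymp t\chi_t.
\end{align}
Moreover, $ct^{-1}\le\theta_t\le Ct^{-1/(2\alpha)}$ for some $c,C\in(0,\infty)$.
\item
If one of $\rho,\eta,\nu$ exists, then all three exist, and
\begin{align}\label{exps}
\nu=\eta+2\rho,&&\alpha\nu=1+\eta.
\end{align}
\end{enumerate}
\end{thm}

\paragraph{Remark:}
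\begin{enumerate}
\item
The proof in \cite{s18} rests on the box-crossing property of Duminil-Copin, Tassion and Teixeira \cite{dctt}, and on the fact that crossing paths meet. Here paths jump over each other on every scale, and we use neither. We need no small parameter and no assumption on critical exponents.
\item
The threshold $\frac12$ cannot be lowered. For $\alpha<\frac12$ and sufficiently spread-out kernels, Chen and Sakai \cite{cs08,cs11} proved that $\chi_t\asymp1$ and $\xi_t\asymp t^{1/\alpha}$. The tree-graph inequality \cite{an84} then gives $\theta_t\ge c/t$, so that $\xi_t\theta_t^2/\chi_t$ diverges.
\item
The relations \eqref{exps} were predicted by field-theoretic methods \cite{hh99,jowh99}. The closest rigorous work is that of Hutchcroft \cite{h25}, who proved hyperscaling for unoriented long-range percolation in low effective dimension. From it we borrow the plan of showing that a failure of hyperscaling forces mean-field behavior, which is inconsistent in low dimensions. The counting of boundary bonds in \eqref{bdry} below is as in \cite{bb24}. Record scales, and comparisons between an arm and a single point, are used by Guo, Li and Zeng \cite{glz} for percolation on $\Z^3$.
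\item
Orientation causes an extra difficulty. Clusters with many ancestors need not, a priori, be the ones with many descendants. To rule this out, we show that any surviving cluster is worth a fixed fraction of the best one, in the sense of \eqref{Xdef} below.
\item
The theorem does not cover $\alpha\ge1$ or higher dimensions. The obstacle for $\alpha\ge1$ is that \eqref{bdry} fails. Existence of the exponents also remains open.
\end{enumerate}

\section{Proof of Theorem~\ref{thm:main}}
From now on, $\alpha\in(\frac12,1)$, $\kappa=\frac1\alpha-1\in(0,1)$ and $p\ge\pc/2$. The constants $c,C$ depend only on $J$ and $q$, and may change from line to line. Since $J$ is symmetric, the model is invariant under time reversal.

A \emph{coverage function} is a function of $A\subset\Z$ of the form
\begin{align}
F(A)=\mu\big(\{B:B\cap A\ne\varnothing\}\big),
\end{align}
finite on finite sets, where $\mu$ is a measure on subsets of $\Z$. It is increasing and subadditive. We call $F$ \emph{invariant} if $\mu$ is translation invariant. Examples are $\Lambda(A)=|A|$ and $\theta_t(\cdot)$. The function
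\begin{align}
P_tF(A)=\mE F(\cC_t(A))
\end{align}
is again a coverage function, obtained by replacing $B$ with its set of ancestors. Let $\cF_s=\{P_sF:F\text{ invariant}\}$. These classes decrease in $s$.

For a set of bonds $\cE$, define $\cC_t^\cE(A)$ by using only the bonds in $\cE$. For invariant $F$, let
\begin{align}
m_t(F)=\sup\frac{\mE Z^2}{\mE Z},\qquad Z=F'\big(\cC_t^\cE(z)\big),
\end{align}
where the supremum is over points $z\in\Z\times[0,t]$, finite sets $\cE$ and coverage functions $F'\le F$, and $0/0=0$. This is the largest size-biased value of the cluster of a single point. It is nondecreasing in $t$.

\begin{lmm}\label{lmm:m}
Let $F$ be invariant and $M=m_t(F)$.
\begin{enumerate}[(i)]
\item
For any $A\subset\Z\times[0,t]$, any $\cE$ and any coverage function $F'\le F$, the variable $Z=F'(\cC_t^\cE(A))$ satisfies
\begin{align}\label{var}
\mE Z^2\le(\mE Z)^2+M\,\mE Z.
\end{align}
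The first term on the right can be dropped if $A$ is a single point.
\item
We have $m_1(F)\le(1+\chi_1)F(o)$ and
\begin{gather}
m_{s+t}(F)\le m_s(P_tF)+m_t(F),\label{subadd}\\
P_sF(o)\le\theta_s\,m_t(F)\qquad(0\le s\le t).\label{cs}
\end{gather}
\item
Let $M>0$, $0=u_0<\dots<u_n=t$ and $\ell_i=u_i-u_{i-1}$. Define the invariant coverage functions
\begin{align}
W_i(A)=\mP\Big(F\big(\cC_t(x,u_i)\big)\ge M/8\text{ for some }x\in A\Big).
\end{align}
There is an absolute constant $c_0\in(0,\frac12)$ such that
\begin{align}\label{alt}
\max_{1\le i\le n}m_{\ell_i}(P_{t-u_i}F)\ge\frac M{32}
\qquad\text{or}\qquad
\sum_{i=1}^{n-1}m_{\ell_i}(P_{\ell_{i+1}}W_{i+1})\ge c_0.
\end{align}
\end{enumerate}
\end{lmm}

We will also localize clusters. For $D\in\N$, divide $\Z$ into intervals $Q$ of $D$ sites, called cells, with an independent uniform offset. Since $\alpha<1$, there is a constant $C_J\ge1$ such that
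\begin{align}\label{bdry}
\frac1D\sum_{x\in Q,\,y\notin Q}J(y-x)=\sum_xJ(x)\min\Big\{\frac{|x|}D,1\Big\}\le C_JD^{-\alpha}.
\end{align}
Let $\cC^Q_t$ use only the bonds inside $Q$. Split each path at the first bond that leaves its cell, and use subadditivity, the Markov property and \eqref{bdry}. For invariant $F$ and finite $A\subset\Z$, this yields
\begin{align}\label{cell}
\mE\sum_QF\Big(\cC_t(A\cap Q)\setminus\cC_t^Q(A\cap Q)\Big)
\le C_JD^{-\alpha}\sum_{s<t}\chi_s(A)\,P_{t-s-1}F(o).
\end{align}

We approach $\pc$ from below. For $p<\pc$, let
\begin{align}
\zeta=\max\{t:G_{8t}\le G_\infty/2\}.
\end{align}
Then $\zeta\to\infty$ as $p\uparrow\pc$. We assume $\zeta\ge100$, so that in particular $G_\infty\le2G_{16\zeta}$. Let $X\ge1$ be the smallest number such that
\begin{align}\label{Xdef}
m_t(F)\,\theta_{2t}(A)\le X\,P_tF(A)
\end{align}
for all $1\le t\le\zeta$, all $F\in\cF_{\lfloor t/8\rfloor}$ and all finite $A\subset\Z$. It is finite, by Lemma~\ref{lmm:m}(ii) and the trivial bounds
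\begin{align}\label{triv}
\theta_tF(o)\le P_tF(A)\le|A|\,\chi_tF(o)\qquad(A\ne\varnothing).
\end{align}
Finally, let
\begin{align}
\Gamma=1\vee\max_{1\le t\le\zeta}\frac{G_t}{t\chi_t},&&
\Delta=\max_{1\le t\le\zeta}tG_{16t}^\kappa\theta_t^2,&&
N=\max\{2,X,\Gamma,\Delta\}.
\end{align}
We write $f\lesssim g$ if, for every $\vep>0$, we have $f\le C_\vep N^\vep g$ with $C_\vep$ depending only on $J$ and $\vep$. Our goal is to bound $N$ uniformly in $p$. The next lemma gives a priori estimates, and the one after it improves them.

\begin{lmm}\label{lmm:apriori}
Let $F$ be invariant and let $A\subset\Z$ be finite.
\begin{enumerate}[(i)]
\item We have
\begin{align}
s\theta_s&\le CX\,t\theta_t&&(1\le s\le t\le4\zeta),\label{a1}\\
P_vF(o)&\le CX^2P_{v'}F(o)&&(0\le v'-v\le v\wedge\tfrac\zeta2),\label{a2}\\
s\chi_v&\le CX^2(G_{v+s}-G_v)&&(1\le s\le v\wedge\zeta),\label{a3}\\
\theta_{2s}(A)&\le4X\Gamma\,\theta_s\,G_{3s}(A)/G_{3s}&&(1\le s\le\zeta/3).\label{a4}
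\end{align}
\item For $1\le s\le t\le\zeta$,
\begin{gather}
tG_t^\kappa\theta_t^2\ge N^{-C},\qquad\theta_t\le N^C(s/t)^{1/2}\theta_s,\label{b1}\\
N^{-C}(t/s)G_s\le G_t\le G_{16t}\le N^C(t/s)^{1/\kappa}G_s,\label{b2}\\
P_tF(A)\le N^C\frac{G_t(A)}{G_t}\max_{v<t}P_vF(o),\label{b3}\\
P_tF(o)\le N^CP_sF(o)\qquad\text{if }t\le2s\le\zeta,\label{b4}\\
m_s(\Lambda)\le N^C(s/t)^{1/2}\frac{G_t}{t\theta_t}.\label{b5}
\end{gather}
\end{enumerate}
\end{lmm}

\begin{lmm}\label{lmm:main}
\begin{enumerate}[(i)]
\item
We have $X\lesssim1$, $\Gamma\lesssim1$, and $m_t(\Lambda)\lesssim G_{2t}/(t\theta_t)$ for $1\le t\le\zeta$.
\item
There is an $N_0$, depending only on $J$, such that $N\ge N_0$ implies $\Delta<N$.
\end{enumerate}
\end{lmm}

\Proof{Proof of Theorem~\ref{thm:main} assuming Lemmas~\ref{lmm:m}--\ref{lmm:main}.}
If $N$ were large enough, Lemma~\ref{lmm:main} would make each of $X,\Gamma,\Delta$ smaller than $N$. Hence $N\le C$. Let $p\uparrow\pc$ with the times fixed. The definitions of $\Gamma$ and $\Delta$, together with \eqref{a1}, \eqref{a3}, \eqref{b1} and \eqref{b2}, show that at $\pc$, for all $1\le s\le t$,
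\begin{align}\label{crit}
G_t\asymp t\chi_t,&&tG_t^\kappa\theta_t^2\asymp1,&&s\theta_s\le Ct\theta_t,&&\chi_s\le C\chi_t.
\end{align}
In particular, $\chi_t\asymp G_t^{1/\alpha}\theta_t^2$. Since $G_t\ge t$, we also get the stated bounds on $\theta_t$.

It remains to show that $\xi_t\asymp G_t^{1/\alpha}$. By \eqref{cell} and \eqref{crit},
\begin{align}
\sum_{|x|\ge D}\tau(x,t)\le CD^{-\alpha}G_t\chi_t\qquad(D\in\N).
\end{align}
As $q<\alpha$, this gives $\xi_t\le CG_t^{1/\alpha}$. For the converse we argue as in \cite{s02}. A connection from the origin to $(x,t)$ requires survival from both ends, so $\tau(x,t)\le\theta_{\lfloor t/2\rfloor}^2\le C\theta_t^2$. By Markov's inequality,
\begin{align}
\frac{\chi_t}2\le\sum_{|x|\le2^{1/q}\xi_t}\tau(x,t)\le C(\xi_t+1)\theta_t^2.
\end{align}
Thus $\xi_t+1\ge cG_t^{1/\alpha}$, and the $1$ can be dropped because $G_t\to\infty$ and $\xi_t>0$. This proves (i). Each of $\theta_t,\chi_t,\xi_t$ is now comparable to a power of $t$ times a nonzero power of $G_t$, which proves (ii).
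\QED

\bigskip

The remaining sections prove the three lemmas in turn.

\section{Proof of Lemma~\ref{lmm:m}}
\Proof{Proof of Lemma~\ref{lmm:m}(i).}
By monotone convergence, we may take $\cE$ and $A=\{z_1,z_2,\dots\}$ finite. The claim for a single point is then the definition of $M$.

In general, write $Z=\sum_jZ_j$, where $Z_j$ is the measure of the sets $B$ that are reached from $z_j$ but not from $z_1,\dots,z_{j-1}$. Condition on the space-time cluster of $z_1,\dots,z_{j-1}$. The bonds not touching it are unexplored. The variable $Z_j$ is a coverage function, at most $F$, of the cluster of $z_j$ in those bonds. Hence $\mE Z_j^2\le M\,\mE Z_j$.

Two sets $B,B'$ counted in different $Z_j$ are reached by disjoint paths. Integrating the BK inequality \cite{bk85} over $B$ and $B'$, we obtain
\begin{align}\label{bk}
\mE Z^2\le(\mE Z)^2+\mE\sum_jZ_j^2,
\end{align}
and \eqref{var} follows.
\QED

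\Proof{Proof of Lemma~\ref{lmm:m}(ii).}
Given that a point reaches $B$ in one step, its expected number of occupied bonds is at most $1+\chi_1$. This gives the bound on $m_1$. For \eqref{subadd}, it suffices to consider a starting point before time $s$. Condition on its cluster at time $s$ and use \eqref{var}. The conditional mean is a coverage function of that cluster bounded by $P_tF$, so the claim follows. Finally, $Z=F(\cC_s(o))$ satisfies $(\mE Z)^2\le\theta_s\mE Z^2\le\theta_sm_s(F)\mE Z$, which gives \eqref{cs}.
\QED

\Proof{Proof of Lemma~\ref{lmm:m}(iii).}
Let $y=M/32$, and suppose that $m_{\ell_i}(P_{t-u_i}F)<y$ for all $i$. Choose $z,\cE,F'$ such that $Y_0=\mE Z>0$ and $\mE Z^2\ge MY_0/2$. Reveal the bonds of $\cE$ one at a time in order of time, and let $Y_k$ be the conditional mean of $Z$ after $k$ steps. Write $d_k=Y_k-Y_{k-1}$, and let $Y^{(i)}$ be the value once all bonds before time $u_i$ are revealed.

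Adding a point at time $s$ raises the conditional mean by at most $P_{t-s}F(o)$, which is less than $y$ by \eqref{cs}. Hence $Y_0\le y$ and $|d_k|\le y$. We can apply \eqref{var} after any step, with the points reached so far and the unrevealed bonds. In particular, the conditional variance of $Z$ after $k$ steps is at most $MY_k$.

We first bound the third moment by Garsia's argument \cite{g73}. Let $Y_k^*=\max_{j\le k}Y_j$ and $Y^*_{-1}=0$. By Doob's inequality,
\begin{align}
\mE\sum_kY^*_{k-1}d_k^2=\mE\sum_{j\ge0}(Y_j^*-Y^*_{j-1})\sum_{k>j}d_k^2
\le M\,\mE\max_jY_j^2\le4M\,\mE Z^2.
\end{align}
Therefore
\begin{align}\label{third}
\mE Z^3=Y_0^3+\mE\sum_k(3Y_{k-1}d_k^2+d_k^3)\le13M\,\mE Z^2\le13M^2Y_0.
\end{align}

Let $\sigma$ be the first $k$ with $Y_k>y$, so that $Y_\sigma\le2y$. Let $I$ be the index of the interval $[u_{I-1},u_I]$ that contains the $\sigma$th bond, with $I=\infty$ if $\sigma=\infty$. Then $\mP(I<\infty)\le32Y_0/M$. By two applications of \eqref{var}, the conditional second moment of $Y^{((I+1)\wedge n)}$, given the first $\sigma$ steps, is at most $Y_\sigma^2+2yY_\sigma\le4yY_\sigma$.

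Let $i_0$ be the first index such that $u_{i_0}$ is later than $z$. It exists, since otherwise $Z=Y_0\le y$. For $i_0\le i<n$, let $E_i$ be the event that some $x\in\cC^\cE_{u_{i+1}}(z)$ satisfies $F'(\cC_t^\cE(x,u_{i+1}))\ge M/8$. Let $E=\{I<n\}\cap E_I$. On $\{I<n\}$ we apply \eqref{bk} at time $u_{I+1}$, noting that $\sum_jZ_j^2\le\frac M8Z+Z^2\mathbf1_E$. On $\{I=n\}$ we have $Z=Y^{(n)}$, and on $\{I=\infty\}$ we have $Z\le y$. Altogether,
\begin{align}
\frac M2Y_0\le\mE Z^2\le4yY_0+\frac M8Y_0+\mE[Z^2;E].
\end{align}
So $\mE[Z^2;E]\ge MY_0/4$. By H\"older's inequality and \eqref{third}, $\mP(E)\ge c_1Y_0/M$ with $c_1=4^{-3}13^{-2}$.

Let $S_i$ be the conditional probability of $E_i$ given the bonds before time $u_i$. The events $E_i$ decrease in $i$ and imply $Z\ge M/8$. Hence $(S_i)$ is a supermartingale with $\mE S_i\le8Y_0/M$. Also, $S_i$ is a coverage function of $\cC^\cE_{u_i}(z)$ that is bounded by $P_{\ell_{i+1}}W_{i+1}$. Applying part (i) in each interval up to the stopping time $I\wedge(n-1)$ gives
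\begin{align}
\mE[S_I^2;I<n]\le\frac{8Y_0}M\sum_{i<n}m_{\ell_i}(P_{\ell_{i+1}}W_{i+1}).
\end{align}
On the other hand, $\mE[S_I;I<n]=\mP(E)$. By the Cauchy--Schwarz inequality, the left-hand side is at least $\mP(E)^2/\mP(I<\infty)\ge c_1^2Y_0/(32M)$. This proves \eqref{alt} with $c_0=c_1^2/256$.
\QED

\section{Proof of Lemma~\ref{lmm:apriori}}
We use the function $H=\sum_{v\ge\zeta}P_v\Lambda\in\cF_\zeta$. By the definition of $\zeta$,
\begin{align}\label{H}
G_\infty/2\le P_vH(o)\le G_\infty\qquad(0\le v\le7\zeta).
\end{align}

\Proof{Proof of Lemma~\ref{lmm:apriori}(i).}
Let $r=\lceil s/4\rceil$ and $k=\lceil t/r\rceil$, so that $kr\le5\zeta$ and $\theta_{2r}\ge c\theta_s$. By \eqref{cs}, \eqref{subadd}, \eqref{Xdef} and \eqref{H},
\begin{align}
\frac{G_\infty}2\le P_{kr}H(o)\le\theta_t\sum_{j<k}m_r(P_{jr}H)\le\theta_t\frac{kXG_\infty}{\theta_{2r}}.
\end{align}
This proves \eqref{a1}.

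For \eqref{a2}, let $\ell=v'-v\ge1$ and $k=\lceil\ell/2\rceil$. Then $\ell+k\le\zeta$ and $v-k\ge\lfloor(\ell+k)/8\rfloor$, so
\begin{align}
P_vF(o)\le\theta_k\,m_{\ell+k}(P_{v-k}F)\le\frac{X\theta_k}{\theta_{2(\ell+k)}}P_{v'}F(o)\le CX^2P_{v'}F(o).
\end{align}
Taking $F=\Lambda$ and summing over $v\le v'<v+\lceil s/2\rceil$ gives \eqref{a3}.

For \eqref{a4}, apply \eqref{Xdef} and \eqref{cs} at time $s$ to $F=\sum_{v=s}^{2s-1}P_v\Lambda$. This gives
\begin{align}
(G_{3s}-G_{2s})\,\theta_{2s}(A)\le X\theta_sG_{3s}(A).
\end{align}
By the definition of $\Gamma$, the difference $G_{3s}-G_{2s}$ is at least $G_{2s}/(3\Gamma)$, hence at least $G_{3s}/(4\Gamma)$.
\QED

\Proof{Proof of Lemma~\ref{lmm:apriori}(ii).}
For bounded $t$ the claims follow from \eqref{triv} and Lemma~\ref{lmm:m}(ii), so let $t$ be large. By \eqref{cell} and $\tau(x,v)\le\theta^2_{\lfloor v/2\rfloor}$,
\begin{align}
\chi_v\le D\theta_{\lfloor v/2\rfloor}^2+C_JD^{-\alpha}\sum_{a<v}\chi_a\chi_{v-a-1}.
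\end{align}
Sum over $\lceil t/2\rceil\le v<t$ and use $\Gamma\le N$ as above, to get
\begin{align}
\frac{G_t}{4N}\le tD\theta^2_{\lfloor t/4\rfloor}+C_JD^{-\alpha}G_t^2.
\end{align}
With $D=\lceil(8C_JNG_t)^{1/\alpha}\rceil$ and \eqref{a1}, this proves the first part of \eqref{b1}. Consequently $tG_{16t}^\kappa\theta_t^2\le N^CsG_s^\kappa\theta_s^2$. This implies the second part of \eqref{b1} and, with \eqref{a1}, the upper bound in \eqref{b2}.

Next, let $1\le\ell\le\zeta/3$, $4\ell\le v\le16\ell$ and $D=\lceil(2C_JG_{16\ell})^{1/\alpha}\rceil$. A path of duration $v$ inside a cell $Q$ survives for time $2\ell$ from each end. Hence
\begin{align}\label{factor}
\mE F\big(\cC_v^Q(A\cap Q)\big)\le\theta_{2\ell}(A\cap Q)\int\theta_{2\ell}(B\cap Q)\,\mu(dB).
\end{align}
We bound both factors by \eqref{a4}. For the first, \eqref{cell} with $F=\Lambda$ gives
\begin{align}
\mE\sum_QG_{3\ell}(A\cap Q)\le2G_{3\ell}(A).
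\end{align}
For the second, note that $\int\mP(x\in\cC_a(B))\,\mu(dB)=P_aF(o)$ by time reversal. Splitting paths at their first exit from $Q$ and using \eqref{bdry}, we get
\begin{align}
\int G_{3\ell}(B\cap Q)\,\mu(dB)\le\big(D+C_JD^{1-\alpha}G_{3\ell}\big)\sum_{a<3\ell}P_aF(o)\le6\ell D\max_{a<3\ell}P_aF(o).
\end{align}
Moreover, $\ell D\theta_\ell^2\le CNG_{16\ell}\le N^CG_\ell$. Summing \eqref{factor} over cells and adding the error term \eqref{cell}, we arrive at
\begin{align}\label{vol}
P_vF(A)\le N^C\frac{G_{3\ell}(A)}{G_{16\ell}}\max_{a<3\ell}P_aF(o)+\frac{G_v(A)}{2G_{16\ell}}\max_{a<v}P_aF(o).
\end{align}
The choice $v=t$, $\ell=\lfloor t/4\rfloor$ proves \eqref{b3}.

With $A=o$, \eqref{vol} shows that $\max_{a\le16\ell}P_aF(o)\le N^C\max_{a\le4\ell}P_aF(o)$. Apply this to $P_{4\ell}F$ with $\ell=\lfloor s/8\rfloor$. For $s\le t\le2s$, it bounds $P_tF(o)$ by $N^C\max_{4\ell\le a\le8\ell}P_aF(o)$. Now \eqref{a2}, used twice, proves \eqref{b4}.

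Apply \eqref{b3} at time $s$ to $H$ and $A=\cC_v(o)$, where $v\le\zeta$, and take expectations. By \eqref{H}, we get $G_{v+s}-G_v\ge N^{-C}G_s$. Summing over multiples $v$ of $s$ proves the lower bound in \eqref{b2}.

Finally, by \eqref{subadd} and \eqref{Xdef},
\begin{align}
m_s(\Lambda)\le m_1(\Lambda)+\sum_{j\ge0:\,2^j<s}m_{2^j}(P_{2^j}\Lambda)
\le C+X\sum_{j\ge0:\,2^j<s}\frac{\chi_{2^{j+1}}}{\theta_{2^{j+1}}}.
\end{align}
By \eqref{a1} and \eqref{a3}--\eqref{b2}, the $j$th term is at most
\begin{align}
N^C\frac{G_{2^j}}{2^j\theta_{2^j}}\le N^C\Big(\frac{2^j}t\Big)^{1/2}\frac{G_t}{t\theta_t},
\end{align}
and the constant obeys the same bound with $j=0$. This proves \eqref{b5}.
\QED

\section{Proof of Lemma~\ref{lmm:main}(i)}
We will show that, for any sufficiently large constant $K$,
\begin{align}\label{strong}
m_t(F)\,\theta_{2t}(A)\lesssim P_tF(A)\qquad\big(1\le t\le\zeta,\ F\in\cF_{\lfloor t/N^K\rfloor}\big).
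\end{align}

\Proof{Proof of Lemma~\ref{lmm:main}(i) assuming \eqref{strong}.}
The bound $X\lesssim1$ is immediate. Let $r=\lfloor t/N^K\rfloor$. By \eqref{strong} and \eqref{a1}, $m_{t-r}(P_r\Lambda)\lesssim\chi_t/\theta_t$. Hence, by \eqref{cs} and \eqref{a1},
\begin{align}
\chi_s\le\theta_{s-r}\,m_{t-r}(P_r\Lambda)\lesssim\frac{t\chi_t}{s+1}\qquad(2r\le s<t).
\end{align}
The sum of $1/(s+1)$ over this range is at most $CK\log N$. For large $K$, \eqref{b2} gives $G_{2r}\le G_t/2$. Therefore $G_t\lesssim t\chi_t$, that is, $\Gamma\lesssim1$.

If $r\ge1$ and $K$ is large, then $m_r(\Lambda)\le G_t/(t\theta_t)$ by \eqref{b5}. The bound on $m_t(\Lambda)$ now follows from \eqref{subadd} and \eqref{a3}. If $r=0$, it follows from \eqref{a3} alone.
\QED

\Proof{Proof of \eqref{strong}.}
Fix $t$ and $\vep>0$, and let $L=\lceil N^\vep\rceil\ge2$. If $t\ge N^{2K}$, let $r=\lfloor t/N^K\rfloor$ and $\cF=\cF_r$. Otherwise, let $r=1$ and $\cF=\cF_0$. In both cases $t/r\le N^{2K}$. Put $U_a(A)=\theta_{2t-a}(A)$. Evaluated along the infection process, this is a martingale in $a$ with values in $[0,1]$.

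We call $[a,b]\subset[0,t]$ \emph{$\lambda$-efficient} if, for every $F\in\cF$ and every finite $A\subset\Z$, there is a $[0,1]$-valued function $\phi$ of the bonds in $[a,b]$ such that
\begin{align}\label{eff}
\mE\phi\le\frac{U_a(A)}{2L},&&
\mE\Big[\phi\,F\big(\cC_b(A\times\{a\})\big)\Big]\ge\lambda\,m_{b-a}(F)\,U_a(A).
\end{align}
We prove two claims.
\begin{enumerate}[(A)]
\item
Let $\lambda\le1/L$. If an interval is divided into at most $L$ intervals, each $\lambda$-efficient and of length at least $r$, then it is $(c_0\lambda/16)$-efficient.
\item
Every interval with length in $[r,2r]$ is $(c/L)$-efficient.
\end{enumerate}
An interval with length in $[r,2L^kr]$ can be divided into at most $L$ intervals with lengths in $[r,2L^{k-1}r]$. After at most $\lceil2K/\vep\rceil$ uses of (A), we find that $[0,t]$ is $(c_\vep/L)$-efficient. This implies \eqref{strong}.

\medskip\noindent\emph{Proof of (A).}
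Let $a=u_0<\dots<u_n=b$ be the division, $A_i=\cC_{u_i}(A\times\{a\})$ and $M=m_{b-a}(F)$. We may assume $M>0$. If the first alternative in \eqref{alt} holds at $i$, we use the function $\phi$ that the $i$th interval provides for $P_{b-u_i}F$ and $A_{i-1}$. It satisfies \eqref{eff} with $\lambda/32$.

Otherwise, let $F_i=P_{\ell_{i+1}}W_{i+1}\in\cF$. Let $\phi_i$ be the function that the $i$th interval provides for $F_i$ and $A_{i-1}$, and let $\Pi_i=\prod_{j\le i}(1-\phi_j)$. By the first condition in \eqref{eff},
\begin{align}
\mE[\Pi_iU_{u_i}(A_i)]\ge\Big(1-\frac1{2L}\Big)\mE[\Pi_{i-1}U_{u_{i-1}}(A_{i-1})],
\end{align}
so all these expectations are at least $U_a(A)/2$. Given the bonds before time $u_i$, the event $\{F(A_n)\ge M/8\}$ has probability at least $F_i(A_i)$. Since $\sum_i\Pi_{i-1}\phi_i\le1$,
\begin{align}
\mP\Big(F(A_n)\ge\frac M8\Big)\ge\sum_{i<n}\mE[\Pi_{i-1}\phi_iF_i(A_i)]
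\ge\frac{\lambda U_a(A)}2\sum_{i<n}m_{\ell_i}(F_i)\ge\frac{c_0\lambda}2U_a(A).
\end{align}
Take $\phi$ to be the multiple of the indicator of this event that has mean $c_0\lambda U_a(A)/2$. This proves (A).

\medskip\noindent\emph{Proof of (B).}
If $t<N^{2K}$, the length is 1 or 2. Then $m_{b-a}(F)\le CF(o)$, and the constant $\phi=U_a(A)/(2L)$ works by \eqref{triv}.

So let $t\ge N^{2K}$, $w=b-a\in[r,2r]$, $F\in\cF_r$ and $M=m_w(F)>0$. It suffices to show that
\begin{align}\label{goal}
\mP\Big(F\big(\cC_b(A\times\{a\})\big)\ge M/16\Big)\ge U_a(A)/18,
\end{align}
since we can again take a multiple of the indicator. Below, the exponents $C$ do not depend on $K$.

\emph{A single trial.}
By \eqref{a2} and \eqref{cs},
\begin{align}\label{flat}
\max_{v\le w}P_vF(o)\le N^CP_wF(o)\le N^C\theta_rM.
\end{align}
Let $\ell=\lfloor r/N^{K_1}\rfloor$, and divide $[a,b]$ into $n\le4N^{K_1}$ intervals with lengths $\ell_i\in[\ell,2\ell]$. By \eqref{Xdef}, \eqref{flat} and \eqref{b1},
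\begin{align}
m_{\ell_i}(P_{b-u_i}F)\le N^CM\theta_r/\theta_{4\ell}\le N^C(\ell/r)^{1/2}M.
\end{align}
We fix the constant $K_1$ so that this is less than $M/32$, and take $K>K_1+1$ so that $\ell\ge1$. By \eqref{alt}, there is an $i<n$ with $m_{\ell_i}(P_{\ell_{i+1}}W_{i+1})\ge c_0/n$. By \eqref{Xdef}, \eqref{a1} and \eqref{b4},
\begin{align}
P_vW_{i+1}(o)\ge2\Theta\qquad(\ell_{i+1}\le v\le\ell_i+\ell_{i+1})
\end{align}
for some $\Theta=N^{-C}\theta_\ell$. Consequently, every point $(x,s)$ with $u_{i-1}<s\le u_i$ satisfies $F(\cC_b(x,s))\ge M/8$ with probability at least $2\Theta$.

Call such a point \emph{good} if the part of $\cC_b(x,s)$ reached by paths inside $[x-D_1,x+D_1]$ has $F$-value at least $M/16$. By \eqref{cell} and \eqref{flat}, the remaining part has mean value at most $N^CD_1^{-\alpha}G_{2r}\theta_\ell M$. By \eqref{b2}, this is at most $\Theta M/16$ for a suitable $D_1=\lceil N^CG_\ell^{1/\alpha}\rceil$. Markov's inequality shows that each point is good with probability at least $\Theta$.

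\emph{The density of good points.}
A good point survives for time $\ell$. By time reversal and \eqref{var}, the number of good points in an interval of $D_1$ sites at a given time therefore has second moment at most
\begin{align}
(D_1\theta_\ell)^2+m_\ell(\Lambda)D_1\theta_\ell\le N^C(D_1\theta_\ell)^2.
\end{align}
Here we used $m_\ell(\Lambda)\le N^CG_\ell^{1/\alpha}\theta_\ell$, which follows from \eqref{b5} and \eqref{b1}. The counts in intervals more than $2D_1$ apart are independent.

Let $D=\lceil N^C\rceil D_1\ge2D_1$. For $u_{i-1}\le s<u_i$, call $(x,s)$ \emph{rich} if $(x+D,x+2D]\times\{s+1\}$ contains at least $D\Theta/2$ good points. If the exponent in $D$ is large enough, Chebyshev's inequality shows that each point is rich with probability at least $\frac12$. Richness depends only on bonds of length at most $D$ from time $s+1$ on.

Given all bonds of length at most $D$, a rich point has an occupied longer bond to a good point with probability at least $1-e^{-cD^{-\alpha}\Theta}$. This is at least $\psi=N^{-C}\theta_\ell/G_\ell$. By \eqref{b5}, we may also assume that $\psi\ell\,m_\ell(\Lambda)\le1$.

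\emph{Many trials.}
Condition on the set $A'$ reached at time $u_{i-1}$. Let $\mathcal K$ be its space-time cluster at the times $u_{i-1},\dots,u_{i-1}+\ell-1$, ordered by time and then by position. Examine the first $k=\lceil1/\psi\rceil$ points of $\mathcal K$. Whether a point is examined depends only on earlier bonds. So the expected number of examined rich points is at least $\frac12\mE[|\mathcal K|\wedge k]$.

Condition also on the bonds of length at most $D$, and reveal the longer bonds in order. At each examined rich point, thin the event of having a longer bond to a good point so that its conditional probability is exactly $\psi$. Let $S$ count the thinned events that occur. Then
\begin{align}
\mE S\ge\tfrac12\mE\big[\psi|\mathcal K|\wedge1\big],&&\mE[S\mid S\ge1]\le1+k\psi\le3.
\end{align}
The variable $Y=\psi|\mathcal K|$ has mean $\psi G_\ell(A')$. By \eqref{var}, its variance is at most $\psi\ell\,m_\ell(\Lambda)\mE Y\le\mE Y$. Hence
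\begin{align}
\mE[Y\wedge1]\ge\frac{(\mE Y)^2}{\mE[Y+Y^2]}\ge\frac{\mE Y\wedge1}3,&&
\mP(S\ge1)\ge\frac{\psi G_\ell(A')\wedge1}{18}.
\end{align}
Finally, by \eqref{b3} and \eqref{b1},
\begin{align}
U_{u_{i-1}}(A')\le N^C\theta_t\frac{G_\ell(A')}{G_\ell}\le N^{C-K/2}\,\psi G_\ell(A')\le\psi G_\ell(A')
\end{align}
if $K$ is large. Since $S\ge1$ implies the event in \eqref{goal}, averaging over $A'$ proves \eqref{goal}.
\QED

\section{Proof of Lemma~\ref{lmm:main}(ii)}
Suppose that $N$ is large and that $tG_{16t}^\kappa\theta_t^2=N$ for some $t\le\zeta$. Let
\begin{align}
L=\lceil N^{\kappa/100}\rceil,&&r=\lceil t/L\rceil,&&R=L^{(1-\kappa)/4}.
\end{align}
We will prove the mean-field bounds
\begin{align}\label{mf}
G_{16t}\le CL\,G_{3r},&&t\theta_t\le R\,r\theta_r.
\end{align}
The first one forces $t\ge L$, since otherwise $r=1$ and $N\le CL^{1+\kappa}$. Thus $r\le2t/L$, and
\begin{align}
N=tG_{16t}^\kappa\theta_t^2\le CR^2L^{\kappa-1}\,rG_{16r}^\kappa\theta_r^2\le CL^{-(1-\kappa)/2}N.
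\end{align}
This is a contradiction, because $\kappa<1$. It therefore suffices to prove \eqref{mf}.

\Proof{Proof of \eqref{mf}.}
By the maximality of $t$, \eqref{a1} and $G_\infty\le2G_{16\zeta}$, we have $G_{16s}\lesssim((s\wedge\zeta)/t)^{1/\kappa}G_{16t}$ for all $s\ge t$. By \eqref{subadd}, \eqref{Xdef}, \eqref{a1}, \eqref{a3} and Lemma~\ref{lmm:main}(i), it follows that, for $s\ge t$,
\begin{align}\label{mass}
m_s(\Lambda)\le m_t(\Lambda)+\frac X{\theta_{2t}}\sum_{i=2}^{\lceil s/t\rceil}\chi_{it}
\lesssim\frac{G_{3s}}{t\theta_t}\lesssim\Big(\frac{s\wedge\zeta}t\Big)^{1/\kappa}\frac{G_{16t}}{t\theta_t}.
\end{align}
Let $T=L^{14}t$ if this is at most $\zeta$, and $T=\infty$ otherwise. By maximality in the first case, and by $p<\pc$ in the second,
\begin{align}\label{drop}
\theta_T\le L^{-7}\theta_t.
\end{align}

Let $j(x)=-\log(1-pJ(x))$, and let $D\in\N$ be the smallest number such that
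\begin{align}\label{D}
\beta:=\sum_{|x|>D}j(x)\le\min\Big\{\frac1{4G_{3r}},\frac{L^2}{G_{16t}}\Big\}.
\end{align}
Both sides are comparable to $D^{-\alpha}$, and $j^*:=\max_{|x|>D}j(x)\le C\beta/D$. Since $D\ge c(G_{16t}/L^2)^{1/\alpha}$, \eqref{mass} gives $m_s(\Lambda)/D\lesssim L^{14/\kappa+4}\theta_t/N$ for all finite $s\le T$. Hence
\begin{align}\label{small}
j^*m_s(\Lambda)\le N^{-1/2}\beta\theta_t\qquad(s\le T).
\end{align}

Call a bond short if its length is at most $D$, and long otherwise. Let $n_a$ be the size at time $a$ of the cluster of the origin formed by short bonds. Let
\begin{align}
\cT=\max\{a:n_a>0\},&&V=\beta\sum_{a<16t}n_a.
\end{align}

\medskip\noindent\emph{Step 1: long bonds act as independent marks.}
Fix a finite $s\le T$. For $z=(x,a)$ with $a<s$, let $\Phi(z)$ be the sum of $j(y-x)$ over all $y$ such that $|y-x|>D$ and $(y,a+1)$ is connected to time $s$. Call $z$ a \emph{success} if it has an occupied long bond to such a point.

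Given the short bonds and all later long bonds, the points at time $a$ are successes independently, with probabilities $1-e^{-\Phi(z)}$. Going backward in time and using auxiliary randomness, we can thus construct independent standard exponential variables $e_z$, independent of the short bonds, such that $z$ is a success exactly when $e_z<\Phi(z)$. The variables $e_z$, $\Phi(z)$ and the bonds before time $a$ are mutually independent. The origin is connected to time $s$ if and only if $\cT\ge s$ or its short cluster contains a success.

The mean of $\Phi(z)$ is $\beta\theta_{s-a-1}$. By time reversal, \eqref{var} and \eqref{small}, its variance is at most $N^{-1/2}\beta\theta_t\,\mE\Phi(z)$. Let $\vep_0=N^{-1/8}\le L^{-4}$. For every $f\ge N^{-1/4}\theta_t$, we obtain
\begin{align}\label{conc}
\begin{aligned}
\mE(\Phi(z)-\beta f)_+&\le\vep_0\beta f&&\text{if }\theta_{s-a-1}\le f,\\
\mE(\beta f-\Phi(z))_+&\le\vep_0\beta f&&\text{if }\theta_{s-a-1}\ge f.
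\end{aligned}
\end{align}
For the second line, first scale $\Phi(z)$ down so that its mean is $\beta f$. These bounds control the two possible errors made in replacing $\{e_z<\Phi(z)\}$ by $\{e_z<\beta f\}$.

\medskip\noindent\emph{Step 2: the mean of $V$.}
Let $f=2L^{-7}\theta_t$. By \eqref{drop}, there is a first finite $s\le T$ with $\theta_s<f$. Step 1 gives
\begin{align}
f>\theta_s\ge\mE[1-e^{-fV}]-\vep_0f\,\mE V.
\end{align}
By Lemma~\ref{lmm:m}(i), \eqref{mass} and \eqref{D},
\begin{align}
\mE V^2\le16t\beta\,m_{16t}(\Lambda)\,\mE V\le L^3\,\mE V/\theta_t.
\end{align}
Since $1-e^{-y}\ge y-y^2/2$, we conclude that $(1-2L^{-4})\mE V<1$. Hence
\begin{align}\label{EV}
\mE V\le1+L^{-3}.
\end{align}

\medskip\noindent\emph{Step 3: the first bound in \eqref{mf}.}
Splitting a path at its first long bond gives
\begin{align}
\chi_v\le\mE n_v+\beta\sum_{a<v}\mE n_a\,\chi_{v-a-1}.
\end{align}
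The times $a<r$ contribute at most $\beta G_r\le\frac14$ to $\mE V$. By \eqref{EV},
\begin{align}
\beta\sum_{a<16t}e^{-a/t}\mE n_a\le e^{-1/L}\mE V+\frac{1-e^{-1/L}}4\le1-\frac1{2L}.
\end{align}
Therefore $\sum_{v<16t}e^{-v/t}\chi_v\le2L\,\mE V/\beta$, and so $G_{16t}\le CL/\beta$. For large $N$, the minimum in \eqref{D} must then be its first term. Thus $\beta\asymp1/G_{3r}$, which proves the first bound. As noted after \eqref{mf}, it follows that $r\le2t/L$.

\medskip\noindent\emph{Step 4: the second bound in \eqref{mf}.}
Apply \eqref{a4} to the short cluster $A$ at time $a$. Splitting paths at their first long bond shows that $G_{3r}(A)$ is at most $1+\beta G_{3r}\le2$ times its analogue for short bonds. Hence
\begin{align}\label{life}
\mP(\cT\ge a+2r)\lesssim\theta_r\,\beta\sum_{v=a}^{a+3r-1}\mE n_v.
\end{align}

We show by induction that $\theta_s\le f_s:=Rr\theta_r/s$ for $1\le s\le t$. For $s\le r$ this follows from \eqref{a1} and $X\lesssim1$, and for $r\le s\le Rr$ it follows from monotonicity. Let $s>Rr$, and write
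\begin{align}
f=f_s\in[\theta_r/L,\theta_r],&&Y=fV,&&\delta=\min\Big\{\frac{\cT+1}s,\frac12\Big\}.
\end{align}
If $\delta<\frac12$, then $f_{s-a-1}\le(1+2\delta)f$ for all $a\le\cT$. By Step 1 and the induction hypothesis,
\begin{align}
\theta_s\le\mP(\delta=\tfrac12)+\mE\big[1-e^{-(1+2\delta)Y};\delta<\tfrac12\big]+2\vep_0f\,\mE V.
\end{align}
Let $g(y)=y-1+e^{-y}$, so that $\frac13\min\{y,y^2\}\le g(y)\le y$. We have
\begin{align}
1-e^{-(1+2\delta)Y}\le Y-g(Y)+2\delta(Y\wedge1)\le Y-\tfrac12g(Y)+6\delta^2,
\end{align}
and the right-hand side exceeds 1 when $\delta=\frac12$. Therefore
\begin{align}\label{super}
\theta_s\le(1+2\vep_0)f\,\mE V-\tfrac12\mE g(Y)+6\mE\delta^2.
\end{align}

To bound the last term, note that $\mE\delta^2\le s^{-2}\sum_{a<s/2}(2a+1)\mP(\cT\ge a)$. For $a<4r$ we use \eqref{a1} and monotonicity. For $a\ge4r$ we use \eqref{life} at $a-2r$. Each $v$ then appears at most $3r$ times and satisfies $a/2\le v<s$, and $v/s\le2\delta$ whenever $n_v>0$. Thus
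\begin{align}
\mE\delta^2\lesssim\frac{r^2\theta_r}{s^2}+\frac{r\theta_r}s\mE[V\delta]
\le\frac1R\Big(\frac{f^2}{\theta_r}+3\mE g(Y)+\mE\delta^2\Big),
\end{align}
where we used $Y\delta\le3g(Y)+\delta^2$. Since $R$ is at least a fixed positive power of $N$, \eqref{super} yields, for large $N$,
\begin{align}\label{last}
\theta_s\le(1+2\vep_0)f\,\mE V-\frac14\mE g(Y)+\frac{f^2}{1000\,\theta_r}.
\end{align}

If $\mE V<\frac12$, the right-hand side is less than $f$. Otherwise $\mE[V;\cT\ge r]\ge\frac14$, because $\beta G_r\le\frac14$. We also have $\mP(\cT\ge r)\le\theta_r$ and
\begin{align}
Y\le\frac f{8\theta_r}+\frac{24\theta_r}fg(Y).
\end{align}
Taking the expectation on $\{\cT\ge r\}$ gives $\mE g(Y)\ge f^2/(192\,\theta_r)$. By \eqref{EV}, \eqref{last} and $f\ge\theta_r/L$, we obtain $\theta_s\le f(1+2L^{-3}-c/L)\le f$. This completes the induction, and the case $s=t$ is the second bound in \eqref{mf}.
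\QED

\end{document}
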